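\documentclass[11pt,a4paper]{amsart}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lel}{\mathcal{L}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[A local approach to edge universality]
{A local approach to hard and soft edge universality in one and several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove edge universality for random normal matrices, and for weighted polynomial Bergman kernels on \(\C^d\), with potentials of class \(C^2\). At a hard edge in the plane, the wall need only be \(C^{1,\alpha}\) near the point of observation and is arbitrary elsewhere. In \(\C^d\) we obtain the limit at \(C^2\) walls, where it depends on the Levi form. At a soft edge, the error-function kernel appears at each non-degenerate point where the droplet has a tangent half-space, and for \(C^3\) potentials this covers almost every non-degenerate point of the essential boundary. The results settle conjectures of Molag on \(\C^d\), and of Ameur, Kang, Makarov and Wennman on cusps and double points. The proofs rest on a \(\bar\partial\)-estimate that remains effective at the edge and on a Liouville theorem for the Monge--Amp\`ere obstacle problem.
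\end{abstract}

\maketitle

\section{Introduction}
Universality predicts that the microscopic statistics of a large random matrix near a point are decided by a small amount of local information. For normal matrix ensembles this is known in the bulk \cite{AHM,BermanBulk}, where the limit is the \emph{Ginibre kernel}
\[
G(\zeta,\eta)=e^{\zeta\cdot\bar\eta-\frac12(|\zeta|^2+|\eta|^2)}.
\]
(We write \(\zeta\cdot\eta=\sum\zeta_j\eta_j\), so that the formula makes sense on \(\C^d\).) At the edge of the spectrum, the general theorems require real-analytic data and global control of the geometry. Hedenmalm and Wennman \cite{HW} obtained the error-function kernel along a soft edge that is an analytic Jordan curve. Cronvall and Wennman \cite{CW} allowed finitely many such curves, and they proved the first general results for hard and soft/hard edges, again with analytic potentials and interfaces. For the corresponding kernels on \(\C^d\), the edge behavior was left as an open problem by Berman \cite{BermanBulk}. Molag \cite{Molag} conjectured the answer and verified it for radial potentials and for sums of planar ones.

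Theorems~\ref{thm:hard} and \ref{thm:soft} below extend the three main theorems of \cite{CW} to \(C^2\) potentials, to interfaces that have finite smoothness near a single point, and to all dimensions. Theorem~\ref{thm:slab} identifies the limits near singular boundary points, and Theorem~\ref{thm:ae} gives a soft-edge result with no hypothesis on the droplet.

\subsection{Edge regimes for weighted polynomial kernels}
Let \(Q\in C^2(\C^d)\) be real-valued, with
\begin{equation}\label{eq:growth}
\liminf_{|z|\to\infty}\frac{Q(z)}{\log|z|^2}>1 .
\end{equation}
We write \(dA\) for Lebesgue measure divided by \(\pi^d\), \(|E|\) for the \(dA\)-measure of a set, \(\ddb Q\) for the complex Hessian and \(\Delta\) for its trace. The ball \(B(0,r)\) is denoted \(B_r\), and ``psh'' means plurisubharmonic.

Let \(\Omega\subset\C^d\) be an open, possibly empty, forbidden region whose complement \(\Sigma\) has positive measure. For large \(n\), let \(\mathbf K_n\) be the reproducing kernel of the polynomials of degree at most \(n-1\) in \(L^2(\Sigma,e^{-nQ}dA)\), and put
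\[
K_n^\Omega(z,w)=\mathbf K_n(z,w)\,e^{-\frac n2(Q(z)+Q(w))},\qquad z,w\in\C^d .
\]
This is the correlation kernel of a determinantal process on \(\Sigma\). For \(d=1\) it describes the eigenvalues of a random normal matrix conditioned to avoid \(\Omega\). The process is unchanged if the kernel is multiplied by a \emph{cocycle} \(g(z)\overline{g(w)}\), \(|g|=1\).

Let \(\Lel\) be the class of psh functions \(v\le\log(1+|z|^2)+O(1)\). Let \(\check Q\) be the largest member of \(\Lel\) below \(Q\), and put \(S^*=\{\check Q=Q\}\). By Berman \cite{BermanCn}, \(\check Q\) is locally \(C^{1,1}\) and equals \(\log(1+|z|^2)+O(1)\), the set \(S^*\) is compact, \(\ddb Q\ge0\) on \(S^*\), and
\begin{equation}\label{eq:MA}
d\sigma:=d!\det(\ddb\check Q)\,dA=d!\,1_{S^*}\det(\ddb Q)\,dA
\end{equation}
is a probability measure. Its support \(S\subset S^*\) is the \emph{droplet}.

When \(\Omega=\emptyset\), the boundary of \(S\) is a \emph{soft edge}, and when \(\Omega=S^c\) it is a \emph{soft/hard edge}. Both are seen at scale \(n^{-1/2}\). With \(\gamma(z)=(2\pi)^{-1/2}e^{-z^2/2}\), their profiles are
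\[
\Phi(z)=\int_{-\infty}^0\gamma(t-z)\,dt=\frac12\operatorname{erfc}\frac z{\sqrt2},
\qquad
\Psi(z)=\int_{-\infty}^0\frac{\gamma(t-z)}{\Phi(t)}\,dt .
\]
The profile \(\Phi\) also occurs for partial Bergman kernels that come from a circle action or from a Toeplitz operator \cite{RS,ZZ}.

A part of \(\partial\Omega\) that lies inside the droplet is a \emph{hard edge}, and there the normal scale is \(n^{-1}\). Before \cite{CW}, the planar limit had been found for fixed weights \cite{Lubinsky} and for radial models, see e.g.\ \cite{Seo}. In higher dimension, Berman \cite{BermanConcave} obtained boundary limits of the same kind as \eqref{eq:B} below for pseudoconcave domains, under a compatibility condition between the curvatures of the weight and of the boundary.

\subsection{Main results}
The only standing assumptions are that \(Q\) is \(C^2\) and satisfies \eqref{eq:growth}. We zoom in at a point \(z_0\) where \(\ddb Q(z_0)>0\), and we write \(\|v\|_0^2=\sum\partial_j\bar\partial_kQ(z_0)v_j\bar v_k\). All limits of kernels are locally uniform on \(\C^d\times\C^d\).

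We begin with hard edges. We say that \(\Omega\) is of class \(C^k\) near \(z_0\in\partial\Omega\) if it is locally the region on one side of a \(C^k\) graph. Let \(\delta\) be the signed distance to \(\partial\Omega\), positive in \(\Omega\), and let \(\mathbf n\) be the unit normal at \(z_0\) pointing into \(\Sigma\). If \(d\ge2\) and \(\Omega\) is of class \(C^2\) near \(z_0\), choose a \(\|\cdot\|_0\)-orthonormal basis \(e_2,\dots,e_d\) of the complex tangent space that diagonalizes the Levi form of \(\delta\). With \(\zeta'=(\zeta_2,\dots,\zeta_d)\), this means that
\begin{equation}\label{eq:levi}
\delta\Big(z_0+\sum_{j\ge2}\zeta_je_j\Big)=\re P(\zeta')+\sum_{j\ge2}\ell_j|\zeta_j|^2+o(|\zeta'|^2)
\end{equation}
for a holomorphic quadratic form \(P\). For \(d=1\), all terms involving \(\zeta'\) are absent. Finally, let \(V\) be the largest function in \(\Lel\) with \(V\le Q\) almost everywhere on \(\Sigma\) (see Lemma~\ref{lem:V}).

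\begin{mainthm}[Hard edges]\label{thm:hard}
Let \(z_0\in\partial\Omega\cap\Int S\) with \(\ddb Q(z_0)>0\). Assume one of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(d=1\), and \(\Omega\) is of class \(C^{1,\alpha}\) near \(z_0\) for some \(\alpha\in(0,1)\).
\item \(d\ge2\), \(\Omega\) is of class \(C^2\) near \(z_0\), and \(\Sigma\) has positive upper Lebesgue density at each of its points.
\end{enumerate}
Then the limit \(\rho=\lim_{\Omega\ni z\to z_0}(V-Q)(z)/(2\delta(z))\) exists in \((0,\infty)\), and \(\kappa_j:=2\rho\ell_j\ge-1\). Put
\[
Z_n(\zeta)=z_0+\frac1{\sqrt n}\sum_{j\ge2}\zeta_je_j+\frac1n\Big(\frac{\zeta_1}\rho+P(\zeta')\Big)\mathbf n .
\]
There are cocycles \(c_n\) such that
\[
\frac{|\det(\mathbf n,e_2,\dots,e_d)|^2}{\rho^2n^{d+1}}\,K_n^\Omega\big(Z_n(\zeta),Z_n(\eta)\big)\,c_n(\zeta,\eta)\to B_\kappa(\zeta,\eta),
\]
where
\begin{equation}\label{eq:B}
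B_\kappa(\zeta,\eta)=e^{-\frac12(|\zeta'|^2+|\eta'|^2)}\int_0^1\tau e^{-\tau(\zeta_1+\bar\eta_1)}\prod_{j\ge2}(1+\tau\kappa_j)e^{(1+\tau\kappa_j)\zeta_j\bar\eta_j}\,d\tau .
\end{equation}
\end{mainthm}

In the plane the limit is \(\int_0^1\tau e^{-\tau(\zeta+\bar\eta)}d\tau\), and \(\rho\) is the density at \(z_0\), with respect to \(|dz|/2\pi\), of the mass that \(\Delta V\,dA\) places on the wall. In the setting of \cite{CW} this is the balayage density, so Theorem~\ref{thm:hard} contains \cite[Theorem~1]{CW}. Case (a) asks nothing of \(\Omega\) away from \(z_0\). The wall may have corners or fractal parts, it may have infinitely many components, and it may cross \(\partial S\).

For soft edges, we say that \(S\) has a \emph{tangent half-space} \(E\) at \(z_0\) if the indicator function of \((S-z_0)/r\) tends to that of \(E\) in \(L^1_{\rm loc}\) as \(r\to0\). When \(d\ge2\) we also use the condition
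\begin{equation}\label{eq:thick}
|\Sigma\cap B(z,r)|\ge c\,r^{2d},\qquad z\in S,\quad 0<r\le1,
\end{equation}
for some \(c>0\). It is automatic for \(\Omega=\emptyset\), and it holds for \(\Omega=S^c\) if \(S\) has Lipschitz boundary.

\begin{mainthm}[Soft and soft/hard edges]\label{thm:soft}
Suppose that \(\ddb Q(z_0)>0\) and that \(S\) has a tangent half-space \(E\) at \(z_0\). Let \(A\) be a complex-linear map with \(\|A\zeta\|_0=|\zeta|\) that takes \(\{\re\zeta_1\le0\}\) onto \(E\). For suitable cocycles \(c_n\), the kernels
\[
\frac{c_n(\zeta,\eta)}{n^d\det\ddb Q(z_0)}\,K_n^\Omega\Big(z_0+\frac{A\zeta}{\sqrt n},z_0+\frac{A\eta}{\sqrt n}\Big)
\]
converge to
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\Phi(\zeta_1+\bar\eta_1)G(\zeta,\eta)\), if \(\Omega=\emptyset\);
\item \(\Psi(\zeta_1+\bar\eta_1)G(\zeta,\eta)\), if \(\Omega=S^c\) and either \(d=1\) or \eqref{eq:thick} holds.
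\end{enumerate}
\end{mainthm}

For \(d=1\) this contains \cite[Theorems~2 and 3]{CW}. The droplet may now be singular elsewhere, \(\Delta Q\) may vanish elsewhere, and \(S^*\) may be larger than \(S\).

Part (i) proves Conjectures~1 and 2 of \cite{Molag}, read in linear coordinates where \(\ddb Q(z_0)\) is the identity. The first is the case \(\zeta'=\eta'=0\), and the second follows by a unitary rotation. In general coordinates the rescalings displayed in \cite{Molag} should be replaced by \(A\), so that the normal is taken in the metric \(\|\cdot\|_0\). This is forced by the invariance of the model under linear maps.

Theorem~\ref{thm:soft} is a special case of the next result, in which the base point may move.

\begin{mainthm}[Slabs]\label{thm:slab}
Let \(S\subset\Sigma\), and assume \eqref{eq:thick} if \(d\ge2\). Let \(T_n\zeta=z_n+A_n\zeta/\sqrt n\), where \(z_n\to z_0\), \(\ddb Q(z_0)>0\), and the \(A_n\) are complex-linear with \(\|A_n\zeta\|_0\to|\zeta|\). Suppose that, in \(L^1_{\rm loc}\),
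\[
1_S\circ T_n\to1_I(\re\zeta_1),\qquad 1_\Sigma\circ T_n\to1_J(\re\zeta_1),
\]
where \(I\subset J\subset\R\) are closed intervals of positive, possibly infinite, length. Then there are cocycles \(c_n\) such that
\[
\frac{c_n(\zeta,\eta)}{n^d\det\ddb Q(z_0)}\,K_n^\Omega(T_n\zeta,T_n\eta)\to
G(\zeta,\eta)\int_{2I}\frac{\gamma(t-\zeta_1-\bar\eta_1)}{(\gamma*1_{2J})(t)}\,dt .
\]
\end{mainthm}

In particular, the convergence in Theorem~\ref{thm:soft} is uniform on compact \(C^1\) pieces of \(\partial S\) on which \(\ddb Q>0\).

Bounded intervals arise at planar cusps and double points. Near such a point \(z_0=0\), after a rotation, the part of \(S\) in \(\{y>0\}\) is \(\{g_-(y)\le x\le g_+(y)\}\), where \(g_\pm\) are \(C^1\) and \(g_\pm(0)=g_\pm'(0)=0\). Fix \(a>0\), and let \(z_n\to0\) be midpoints of horizontal sections of width \((2a+o(1))/\sqrt{n\Delta Q(0)}\). Then \(\sqrt n\im z_n\to\infty\) and the slopes \(g_\pm'\) tend to zero, so the hypothesis holds with \(I=[-a,a]\). For \(\Omega=\emptyset\) the limit is therefore
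\[
G(\zeta,\eta)\int_{-2a}^{2a}\gamma(t-\zeta-\bar\eta)\,dt ,
\]
as conjectured by Ameur, Kang, Makarov and Wennman \cite{AKMW}. Taking \(J=I\) gives the limit for the gas confined to \(S\). Ameur \cite{Ameur} recently obtained strip kernels in a different regime, the bulk of almost Hermitian ensembles, by a local variant of the method of \cite{CW}.

The last result shows that the hypothesis of Theorem~\ref{thm:soft} is nearly always met. The \emph{essential boundary} of \(S\) is the set of points at which \(S\) has neither density \(0\) nor density \(1\).

\begin{mainthm}[Almost every soft edge]\label{thm:ae}
If \(Q\in C^3(\C^d)\), then \(S\) has locally finite perimeter in \(X=\{\ddb Q>0\}\). Consequently, Theorem~\ref{thm:soft}\textup{(i)} applies at \(\mathcal H^{2d-1}\)-almost every point of the essential boundary of \(S\) in \(X\).
\end{mainthm}

Our arguments use compactness and give no rates. They do not cover the corners of a wall, or the points where a wall crosses \(\partial S\).

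\subsection{Outline of the proofs}
Consider a planar soft edge, and write \(\zeta=x+iy\).

\medskip\noindent{\bf Step 1.} (Blow-up of the obstacle function)\;
After rescaling and subtracting a harmonic polynomial, \(nQ\) tends to \(2x^2\) and \(n\check Q\) tends to \(\phi=2\min(x,0)^2\). In several variables the analogous statement is a Liouville theorem for a degenerate Monge--Amp\`ere equation, which we prove by showing that every blow-up of \(Q-\check Q\) is convex.

\medskip\noindent{\bf Step 2.} (Spectral embedding)\;
A Bernstein--Walsh inequality shows that each limiting kernel is the Laplace transform of a function supported on \((-\infty,0]\). This idea is taken from \cite{CW}, and the compactness argument behind it from \cite{AKM}.

\medskip\noindent{\bf Step 3.} (Transplanting model functions)\;
In \cite{CW} the matching lower bound comes from trial kernels built along a whole analytic curve. We start instead from the Laplace transform \(f\) of a test function on \((-\infty,0)\), cut it off at a large microscopic radius, and correct it to a polynomial. Such transplantation is familiar when the curvature is positive \cite{Tian,DS}. The difficulty here is that \(\check Q\) is harmonic outside \(S\). However, \(|f|^2e^{-\phi}\) decays faster than any power. This leaves room to build a strictly subharmonic weight from \(f\) itself and to glue it to \(n\check Q\) by taking a maximum. The construction uses no information about the droplet away from \(z_0\).

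\medskip
Section~\ref{s:general} carries out Steps 2 and 3 for all regimes at once. Sections~\ref{s:hard} and \ref{s:soft} verify its hypotheses.

\section{Limiting kernels}\label{s:general}
In this section \(V\) is any function in \(\Lel\) with \(V\le Q\) a.e.\ on \(\Sigma\). Let \(T_n\) be polynomial automorphisms of \(\C^d\), so that \(D_n=|\det T_n'|^2\) is constant, and let \(h_n\) be holomorphic polynomials. Put
\[
q_n=nQ\circ T_n-2\re h_n,\qquad \phi_n=nV\circ T_n-2\re h_n,\qquad w_n=(1_\Sigma\circ T_n)\,e^{-q_n}.
\]
Then \(\phi_n\) is psh and \(w_n\le e^{-\phi_n}\) a.e. The space
\(\mathcal P_n=\{(p\circ T_n)e^{-h_n}:\deg p\le n-1\}\subset L^2(w_ndA)\)
has reproducing kernel
\[
L_n(\zeta,\eta)=D_n\mathbf K_n(T_n\zeta,T_n\eta)\,e^{-h_n(\zeta)-\overline{h_n(\eta)}}.
\]
Hence, for a cocycle \(c_n\),
\begin{equation}\label{eq:KL}
c_n(\zeta,\eta)\,D_nK_n^\Omega(T_n\zeta,T_n\eta)=L_n(\zeta,\eta)\,e^{-\frac12(q_n(\zeta)+q_n(\eta))}.
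\end{equation}
Write \(\zeta=x+iy\) with \(x,y\in\R^d\). We make two hypotheses.
\begin{enumerate}[label=(H\arabic*)]
\item \(\phi_n(\zeta)\to\phi(x)\) locally uniformly and \(w_n(\zeta)\to w(x)\) in \(L^1_{\rm loc}\), where \(\phi\) is continuous and \(w\) is not a.e.\ zero.
\item There are \(C,N\) such that \(\limsup_n\sup_{|\zeta|\le R}L_n(\zeta,\zeta)e^{-\phi(x)}\le CR^N\) for all \(R\ge1\).
\end{enumerate}
The function \(\phi\) is psh and independent of \(y\), so it is convex. Define
\[
\phi^*(t)=\sup_x\,(2t\cdot x-\phi(x)),\qquad \Pi=\Int\{\phi^*<\infty\},\qquad m(t)=2^d\int_{\R^d}e^{2t\cdot x}w(x)\,dx .
\]
The convex function \(\phi^*\) is locally bounded on \(\Pi\). Thus \(2t\cdot x-\phi(x)\le C-c|x|\) for \(t\) in a compact subset of \(\Pi\). Since \(w\le e^{-\phi}\), it follows that \(m\) is positive and continuous on \(\Pi\).

\begin{thm}\label{thm:general}
If \textup{(H1)} and \textup{(H2)} hold and \(\Pi\ne\emptyset\), then, locally uniformly,
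\begin{equation}\label{eq:L}
L_n(\zeta,\eta)\to\int_\Pi e^{t\cdot(\zeta+\bar\eta)}\frac{dt}{m(t)} .
\end{equation}
\end{thm}

\subsection{Spectral embedding}
For \(\theta\in C_c^\infty(\R^d)\), let \(\widetilde\theta(\zeta)=\int\theta(t)e^{t\cdot\zeta}dt\). Integration by parts gives, for every \(j\),
\begin{equation}\label{eq:PW}
|\widetilde\theta(\zeta)|\le C_j(1+|\zeta|)^{-j}\max_{t\in\supp\theta}e^{t\cdot x}.
\end{equation}

\begin{lem}\label{lem:spectral}
Let \(k\in L^2(w\,dA)\) be entire, with \(|k(\zeta)|^2\le C(1+|\zeta|)^Ne^{\phi(x)}\). There is \(F\in L^2_{\rm loc}(\R^d)\), vanishing a.e.\ outside \(\Pi\), such that for a.e.\ \(x\) with \(w(x)>0\),
\begin{equation}\label{eq:rep}
k(x+iy)=\int F(t)e^{t\cdot x}e^{it\cdot y}dt
\end{equation}
in the sense of the \(L^2\) Fourier transform. Moreover, for \(\theta\in C_c^\infty(\Pi)\),
\begin{equation}\label{eq:planch}
\int|k|^2w\,dA=\int_\Pi|F|^2m\,dt,\qquad \int\widetilde\theta\,\bar k\,w\,dA=\int_\Pi\theta\bar F\,m\,dt .
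\end{equation}
\end{lem}

\begin{proof}
For \(\theta\in C_c^\infty(\R^d)\) put
\[
\Lambda(\theta)=(2\pi)^{-d}\int_{\R^d}k(x+iy)\,\widetilde\theta(-x-iy)\,dy .
\]
By \eqref{eq:PW} and Cauchy's theorem, this does not depend on \(x\), and
\begin{equation}\label{eq:supp}
|\Lambda(\theta)|\le C_\theta\,e^{\phi(x)/2}\max_{t\in\supp\theta}e^{-t\cdot x},\qquad x\in\R^d .
\end{equation}
For a.e.\ \(x\) with \(w(x)>0\) we have \(k(x+i\,\cdot)\in L^2\), so \(k(x+iy)=\int F_x(t)e^{it\cdot y}dt\) with \(F_x\in L^2\). Parseval's formula gives \(\Lambda(\theta)=\int F_xe^{-t\cdot x}\theta\,dt\). Hence \(F=F_xe^{-t\cdot x}\) is independent of \(x\), which proves \eqref{eq:rep}.

We have \(\phi^*\ge-\phi(0)\) and \(\{\phi^*<\infty\}\subset\overline\Pi\). Convex duality therefore gives \(\phi(x)\le\phi(0)+2\sup_{t\in\Pi}t\cdot x\). If \(\theta\) is supported in a closed ball disjoint from \(\overline\Pi\), choose \(e\in\R^d\) with \(\min_{\supp\theta}t\cdot e>\sup_\Pi t\cdot e\). Taking \(x=se\) with \(s\to\infty\) in \eqref{eq:supp}, we get \(\Lambda(\theta)=0\). Since \(\partial\Pi\) is a null set, \(F=0\) a.e.\ outside \(\Pi\). Finally, \eqref{eq:planch} is Parseval's formula in \(y\), integrated against \(w(x)\,dx\).
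\end{proof}

\subsection{Correction to polynomials}
We use H\"ormander's estimate in the following form. Let \(\psi\) be psh on \(\C^d\), let \(\alpha\) be a smooth, compactly supported, \(\bar\partial\)-closed \((0,1)\)-form, and suppose that \(\psi-c|\zeta|^2\) is psh near \(\supp\alpha\) for some \(c>0\). Then \(\bar\partial u=\alpha\) has a solution with
\begin{equation}\label{eq:Horm}
\int|u|^2e^{-\psi}dA\le\frac2c\int|\alpha|^2e^{-\psi}dA .
\end{equation}
This follows by applying \cite[Lemma~4.4.1]{Hormander} to the weights \(\psi*\varrho_\eps+\eps|\zeta|^2\), where \(\varrho_\eps\) is a radial mollifier, and taking a weak limit as they decrease to \(\psi\).

Fix \(\chi\in C_c^\infty(B_2)\) with \(0\le\chi\le1\) and \(\chi=1\) on \(B_1\), and let \(\chi_R=\chi(\cdot/R)\).

\begin{lem}\label{lem:peak}
Let \(f=\widetilde\theta\) with \(\theta\in C_c^\infty(\Pi)\). There is a constant \(C_f\) with the following property. For each \(R\ge1\) and all \(n\ge n_0(f,R)\), some \(f_n\in\mathcal P_n\) satisfies
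\[
\int_{\C^d}|f_n-\chi_Rf|^2e^{-\phi_n}dA\le C_fR^{-2}.
\]
\end{lem}

\begin{proof}
We may assume that \(f\not\equiv0\). Define
\[
\psi(\zeta)=\max_{s\in\R^d,\ |s|\le1}\log|f(\zeta+is)|^2+(d+2)\log(1+|\zeta|^2).
\]
The maximum is finite, because \(f\) cannot vanish on an open subset of \(\zeta+i\R^d\). It is thus a continuous psh function. It follows that
\begin{equation}\label{eq:psi}
\ddb\psi\ge(1+|\zeta|^2)^{-2}\,\mathrm{Id},\qquad |f|^2e^{-\psi}\le(1+|\zeta|^2)^{-d-2}.
\end{equation}
Since \(\phi^*\) is bounded on \(\supp\theta\), \eqref{eq:PW} shows that \(|f|^2e^{-\phi}\) decays faster than any power of \(|\zeta|\). As \(\phi\) is invariant under imaginary translations, \(\psi-\phi\to-\infty\) at infinity. Put \(C_0=1+\max(\psi-\phi)_+\).

Given \(R\), choose \(M\ge0\) such that \(\psi>\phi-M+1\) on \(B_{3R}\). Then choose \(R'>3R\) such that \(\psi<\phi-M-1\) outside \(B_{R'}\). For large \(n\) we have \(|\phi_n-\phi|<1\) on \(B_{R'+1}\), and we set
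\[
\psi_n=\begin{cases}\max(\psi,\phi_n-M)&\text{on }B_{R'+1},\\ \phi_n-M&\text{outside }B_{R'} .\end{cases}
\]
The two definitions agree on the overlap, so \(\psi_n\) is psh on \(\C^d\). Moreover \(\psi_n=\psi\) on \(B_{3R}\), and \(\psi_n\le\phi_n+C_0\) everywhere, with \(C_0\) independent of \(R\) and \(M\).

Apply \eqref{eq:Horm} with the weight \(\psi_n\), the form \(\alpha=f\bar\partial\chi_R\), and \(c=(1+9R^2)^{-2}\). By \eqref{eq:psi}, the solution satisfies
\[
e^{-C_0}\int|u|^2e^{-\phi_n}dA\le\int|u|^2e^{-\psi_n}dA\le CR^4\int_{R\le|\zeta|\le2R}R^{-2}R^{-2d-4}dA\le CR^{-2}.
\]
The function \(f_n=\chi_Rf-u\) is entire and belongs to \(L^2(e^{-\phi_n}dA)\). So \(f_n=(p\circ T_n)e^{-h_n}\) for an entire function \(p\in L^2(e^{-nV}dA)\). Since \(V\in\Lel\), we get \(\int|p|^2(1+|z|^2)^{-n}dA<\infty\). Hence \(p\) is a polynomial of degree less than \(n-d\), and \(f_n\in\mathcal P_n\).
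\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
By (H2) and the inequality \(|L_n(\zeta,\eta)|^2\le L_n(\zeta,\zeta)L_n(\eta,\eta)\), the kernels \(L_n\) form a normal family. Let \(L\) be the limit along a subsequence. Fix \(\eta\), and put \(k_n=L_n(\cdot,\eta)\) and \(k=L(\cdot,\eta)\). We have \(\int|k_n|^2w_ndA=L_n(\eta,\eta)\), and passing to the limit on balls gives \(k\in L^2(w\,dA)\). By (H2), Lemma~\ref{lem:spectral} applies to \(k\) and provides a function \(F\).

Let \(f=\widetilde\theta\) and \(f_n\) be as in Lemma~\ref{lem:peak}, with \(R>|\eta|+1\). The reproducing property and the bound \(w_n\le e^{-\phi_n}\) give
\[
\Big|f_n(\eta)-\int\chi_Rf\,\bar k_n\,w_n\,dA\Big|\le C/R .
\]
The sub-mean value inequality on \(B(\eta,1)\) gives \(|f_n(\eta)-f(\eta)|\le C/R\). In both bounds \(C\) is independent of \(R\) and of \(n\), once \(n\) is large. Letting \(n\to\infty\) and then \(R\to\infty\), we obtain \(f(\eta)=\int f\bar k\,w\,dA\). By \eqref{eq:planch}, this says that
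\[
\int\theta(t)e^{t\cdot\eta}dt=\int\theta\bar F\,m\,dt,\qquad\theta\in C_c^\infty(\Pi).
\]
Thus \(F=1_\Pi e^{t\cdot\bar\eta}/m\).

The first identity in \eqref{eq:planch} now shows that \(\int_\Pi e^{2t\cdot\re\eta}dt/m<\infty\) for every \(\eta\). So the integral in \eqref{eq:L} converges absolutely and is entire in \(\zeta\). By \eqref{eq:rep} it equals \(k\) on some plane \(x+i\R^d\), and hence everywhere. All limit points therefore coincide. \qed

\medskip
To verify (H2) we will use the following elementary fact.

\begin{lem}\label{lem:cauchy}
Let \(g\) be holomorphic on \(B_1\), and let \(\beta\) differ from a real affine function by at most \(C_0\) on \(B_1\). If \(|g|^2e^{-\beta}\) attains its maximum \(M\) at the origin, then \(|g|^2e^{-\beta}\ge cM\) on \(B_c\), where \(c=c(C_0,d)>0\).
\end{lem}

\begin{proof}
After multiplying \(g\) by an exponential, we may assume \(|\beta|\le C_0\). Then \(|g|^2\le e^{C_0}M\) and \(|g(0)|^2\ge e^{-C_0}M\). Apply Cauchy's estimate to the gradient of \(g\).
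\end{proof}

\section{Hard edges}\label{s:hard}
We first collect the properties of the constrained envelope. We use the fact that \(\{v\in\Lel:\sup(v-\log(1+|z|^2))=0\}\) is compact in \(L^1_{\rm loc}\). For this, and for the lemmas of Choquet and Hartogs, see \cite{GZ}.

\begin{lem}\label{lem:V}
There is a largest \(V\in\Lel\) with \(V\le Q\) a.e.\ on \(\Sigma\). It satisfies \(V\ge\check Q\) and has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let \(D\subset\Omega\) be bounded and open, and let \(v\) be psh near \(\overline D\). If \(v\le V\) on \(\partial D\), then \(v\le V\) in \(D\). If \(d=1\), then \(V\) is harmonic in \(\Omega\).
\item If \(V\) is continuous on a compact set \(E\), then \(\max_E\mathbf K_n(z,z)e^{-nV(z)}\le e^{o(n)}\).
\item \(V\le Q\) at each point where \(\Sigma\) has positive upper density. If all points of \(\Sigma\) are of this kind, then \(V\) is continuous.
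\end{enumerate}
\end{lem}

\begin{proof}
Suppose that \(v_j\in\Lel\) and \(\limsup v_j\le Q\) a.e.\ on \(\Sigma\). Then the numbers \(s_j=\sup(v_j-\log(1+|z|^2))\) are bounded above. Indeed, every subsequence of \(v_j-s_j\) has a further subsequence with a finite limit a.e., and \(|\Sigma|>0\). So the regularized supremum \(V\) of all competitors lies in \(\Lel\). By Choquet's lemma it agrees a.e.\ with the supremum of countably many competitors, so it is itself a competitor. Clearly \(V\ge\check Q\).

(i) Replacing \(V\) by \(\max(V,v)\) in \(D\) gives another competitor. For \(d=1\), so does a Poisson modification in a disc inside \(\Omega\).

(ii) Let \(p_n\) have degree less than \(n\) and norm one, and put \(v_n=\frac1n\log|p_n|^2\). Then \(|\Sigma\cap\{v_n>Q+\eps\}|\le e^{-n\eps}\), so \(\limsup v_n\le Q\) a.e.\ on \(\Sigma\) by the Borel--Cantelli lemma. By the first paragraph, every subsequence has a further subsequence that tends either to \(-\infty\) locally uniformly, or in \(L^1_{\rm loc}\) to a competitor. Hartogs' lemma gives \(\limsup_n\max_E(v_n-V)\le0\). The claim follows, since \(\mathbf K_n(z,z)\) is the maximum of \(|p(z)|^2\) over \(p\) of norm one.

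(iii) Suppose that \(V(z)>Q(z)+2\eps\). As \(r\to0\) we have \(V\le V(z)+o(1)\) on \(B(z,r)\), and \(V\le V(z)-\eps\) a.e.\ on \(\Sigma\cap B(z,r)\). The sub-mean value inequality then forces \(\Sigma\) to have density zero at \(z\).

Now assume that \(V\le Q\) everywhere on \(\Sigma\), and fix \(\eps>0\). The functions \(V*\varrho_s\in\Lel\) decrease to \(V\). By Dini's theorem and \eqref{eq:growth}, \(V*\varrho_s\le Q+\eps\) on \(\Sigma\) for small \(s\). Hence \(V\le V*\varrho_s\le V+\eps\), and \(V\) is continuous.
\end{proof}

For the rest of this section we assume the hypotheses of Theorem~\ref{thm:hard}, with \(z_0=0\), and we put \(u=V-Q\). Fix small \(r,c_0>0\) such that, in a neighborhood of \(\overline B_{4r}\), we have \(\check Q=Q\), the function \(Q-c_0|z|^2\) is psh, and \(\partial\Omega\) is a graph of the assumed class. In case (b) we also arrange that \(\delta\) is \(C^2\) there.

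By Lemma~\ref{lem:V}, on \(\overline B_{4r}\) the function \(u\) is non-negative, vanishes on \(\Sigma\), and is continuous. In case (a), continuity at points of \(\Sigma\) follows from upper semicontinuity and \(u\ge0\).

\subsection{Blow-up of the envelope}

\begin{lem}\label{lem:rho}
After decreasing \(r\), we have \(0\le u\le C\delta_+\) on \(B_{2r}\). Moreover, \(u(z)=(2\rho+o(1))\delta_+(z)\) as \(z\to0\), for some \(\rho>0\).
\end{lem}

\begin{proof}
\emph{Case} (a). Take a \(C^{1,\alpha}\) Jordan domain in \(\Omega\cap B_r\) that agrees with \(\Omega\) near \(0\), and a conformal map \(\varphi\) from the unit disc onto it. By the Kellogg--Warschawski theorem \cite[Theorems~3.5 and 3.6]{Pommerenke}, \(\varphi\) is \(C^{1,\alpha}\) on the closed disc and \(\varphi'\) has no zeros there. The harmonic function \(V\circ\varphi\) has the \(C^{1,\alpha}\) boundary values \(Q\circ\varphi\) on an arc around \(\varphi^{-1}(0)\), so it is \(C^1\) up to that arc. Thus \(u\) is \(C^1\) on \(\overline\Omega\) near \(0\). Since \(u\circ\varphi\) is non-negative and strictly superharmonic, Hopf's lemma shows that its inner normal derivative is positive.

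\smallskip
\emph{Case} (b). We have \(\Delta u\ge-\Delta Q\ge-C\), and \(u\) vanishes on the \(C^2\) hypersurface \(\partial\Omega\). The usual exterior ball barrier gives \(u\le C\delta_+\) on \(B_{2r}\).

For \(p\in\partial\Omega\) near \(0\) and small \(t>0\), write \(p_t=p+t\nabla\delta(p)\). Then \(\delta(p_t)=t\), and every point of \(\Omega\) near \(0\) has this form. We claim that for each \(\eps\in(0,1)\) there is \(\tau>0\) with
\begin{equation}\label{eq:slide}
|u(p_t)-u(p'_t)|\le\eps t,\qquad p,p'\in\partial\Omega\cap B_\tau,\quad0<t<\tau .
\end{equation}

Let \(\Lambda(z)=p'+U(z-p)\), where \(U\) is unitary, \(U\nabla\delta(p)=\nabla\delta(p')\), and \(U=\mathrm{Id}+o(1)\) as \(\tau\to0\). The Hessians of \(\delta\circ\Lambda-\delta\) and \(Q\circ\Lambda-Q\) tend to zero uniformly on \(\overline B_r\). The first of these functions vanishes at \(p\) together with its gradient. Hence, on \(\overline B_r\),
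\[
\delta\circ\Lambda-\delta=o(1)|z-p|^2,\qquad Q\circ\Lambda-Q=l+o(1)|z-p|^2,
\]
with \(l\) real affine. The function
\[
v=(1-\eps)(V\circ\Lambda-l)+\eps\,(Q-c_0|z-p|^2)
\]
is psh near \(\overline B_r\), and
\[
v-Q=(1-\eps)\,u\circ\Lambda-(\eps c_0+o(1))|z-p|^2 .
\]
On \(\partial\Omega\cap\overline B_r\) we have \(u\circ\Lambda\le C(\delta\circ\Lambda)_+=o(1)|z-p|^2\). On \(\partial B_r\) we have \(u\circ\Lambda\le u+o(1)\) and \(|z-p|\ge r/2\). So for small \(\tau\), \(v\le V\) on \(\partial(\Omega\cap B_r)\), and hence in \(\Omega\cap B_r\) by Lemma~\ref{lem:V}(i). Evaluating at \(p_t\), we find
\[
(1-\eps)u(p'_t)-2\eps c_0t^2\le u(p_t).
\]
Since \(u(p'_t)\le Ct\) and the roles of \(p\) and \(p'\) are symmetric, \eqref{eq:slide} follows after rescaling \(\eps\).

Next let \(\lambda=\liminf_{t\to0}u(0_t)/t\). Given \(\eps\), take \(\tau\) from \eqref{eq:slide} and an arbitrarily small \(t\) with \(u(0_t)\le(\lambda+\eps)t\). On \(D=\{0<\delta<t\}\cap B_{\tau/2}\), consider
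\[
b=(\lambda+2\eps)\delta+C_1\delta(t-\delta)+|z|^2 .
\]
We have \(\Delta(\delta(t-\delta))=-\frac12+O(t)\) in \(D\). So \(\Delta b\le\Delta u\) there for small \(t\), if \(C_1\) is a large constant independent of \(t\) and \(\eps\). Also \(u\le b\) on \(\partial D\). This is clear where \(\delta=0\), it follows from \eqref{eq:slide} where \(\delta=t\), and on \(\partial B_{\tau/2}\) we have \(u\le Ct\le\tau^2/4\). By the maximum principle \(u\le b\) in \(D\), so
\[
\limsup_{s\to0}u(0_s)/s\le\lambda+2\eps+C_1t .
\]
Thus \(u(0_s)/s\to\lambda\), and \eqref{eq:slide} gives \(u/\delta\to\lambda\) as \(z\to0\) in \(\Omega\).

Finally, for small \(\eps>0\) the function \(Q+\eps(\delta-|z|^2/r)\) is psh near \(\overline B_r\), and it is at most \(Q\le V\) on \(\partial(\Omega\cap B_r)\). Lemma~\ref{lem:V}(i) gives \(\lambda\ge\eps\). We take \(\rho=\lambda/2\).
\end{proof}

\subsection{The a priori bound}
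Away from \(z_0\) we only have the rough bound in Lemma~\ref{lem:V}(ii). A small perturbation of the weight turns it into a bound of the right order near \(z_0\).

\begin{lem}\label{lem:apriori-hard}
For \(0<\eps\le1\) put \(W=V+\eps(u+c_0|z|^2)\). There is a constant \(C\), independent of \(\eps\), such that
\[
\mathbf K_n(z,z)\le Cn^{d+1}e^{nW(z)},\qquad z\in B_r,\quad n\ge n_0(\eps).
\]
\end{lem}

\begin{proof}
Let \(p\) have degree less than \(n\) and norm one. Let \(M\) be the maximum of \(|p|^2e^{-nW}\) over \(\partial B_r\cup(\Sigma\cap\overline B_r)\). Since \(W=(1+\eps)V-\eps(Q-c_0|z|^2)\), the psh function
\[
\frac1{1+\eps}\Big(\frac1n\log\frac{|p|^2}M+\eps\,(Q-c_0|z|^2)\Big)
\]
is at most \(V\) on \(\partial(\Omega\cap B_r)\). By Lemma~\ref{lem:V}(i), \(|p|^2e^{-nW}\le M\) on all of \(\overline B_r\). It remains to prove that \(M\le Cn^{d+1}\), and we may assume \(M\ge1\).

For \(r/2\le|z|\le r\) and large \(n\), Lemma~\ref{lem:V}(ii) gives \(|p|^2e^{-nW}\le e^{o(n)-n\eps c_0r^2/4}<1\). So \(M\) is attained at a point \(a\in\Sigma\cap B_{r/2}\). We introduce a coordinate \(\xi\in B_1\) around \(a\). In case (a), put \(z=a+\xi/n\). Then \(n\delta_+\le1\), and near \(a\) the set \(\Sigma\) contains a sector of fixed size with vertex \(a\). In case (b), put \(z=a+U(\xi_1/n,\xi'/\sqrt n)\), where \(U\) is unitary with first column \(-\nabla\delta(a)\). Then \(n\delta\le-\re\xi_1+C|\xi|^2\).

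In both cases \(nu\le C\) for \(\xi\in B_1\), by Lemma~\ref{lem:rho}. Hence \(nW\) differs from an affine function of \(\xi\) by a bounded amount. Also, for each \(c\in(0,1]\), the set \(\{\xi\in B_c:z\in\Sigma\}\) has measure bounded below, uniformly in \(a\) and \(n\). The real Jacobian of \(\xi\mapsto z\) is \(n^{-d-1}\), and \(W\ge Q\). Lemma~\ref{lem:cauchy} now gives
\[
1\ge\int_{\Sigma\cap B_r}|p|^2e^{-nW}dA\ge c'Mn^{-d-1}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}
Let \(\Theta(\zeta)=(\zeta_1-\frac12\sum_{j\ge2}\kappa_j\zeta_j^2,\zeta')\) and \(T_n=Z_n\circ\Theta\). This is a polynomial automorphism with \(D_n=|\det(\mathbf n,e_2,\dots,e_d)|^2\rho^{-2}n^{-d-1}\). By \eqref{eq:levi}, locally uniformly,
\[
\rho n\,\delta\circ T_n\to-s(x),\qquad s(x)=x_1-\sum_{j\ge2}\kappa_jx_j^2 .
\]
Write \(Q(z)=2\re H(z)+\|z\|_0^2+o(|z|^2)\) with \(H\) a holomorphic polynomial, and take \(h_n=nH\circ T_n-\frac12\sum_{j\ge2}\zeta_j^2\). Then \(q_n\to2|x'|^2\) locally uniformly. By Lemma~\ref{lem:rho}, (H1) holds with
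\[
\phi(x)=2|x'|^2+2\max(-s(x),0),\qquad w(x)=1_{\{s(x)>0\}}\,e^{-2|x'|^2}.
\]
The convexity of \(\phi\) on \(\{s<0\}\) gives \(\kappa_j\ge-1\). On each ball \(B_R\), the functions \(n(u+c_0|z|^2)\circ T_n\) are bounded by a constant \(C_R\). By Lemma~\ref{lem:apriori-hard}, the upper limit in (H2) is at most \(Ce^{\eps C_R}\) for every \(\eps\). So (H2) holds with \(N=0\).

Write \(t=(-\tau,t')\) and \(a_j=1+\tau\kappa_j\). In the variables \((s,x')\),
\[
2t\cdot x-\phi(x)=-2\tau s-2\max(-s,0)+\sum_{j\ge2}(2t_jx_j-2a_jx_j^2).
\]
Hence \(\Pi=\{0<\tau<1\}\), and there
\[
m(t)=\frac1\tau\prod_{j\ge2}\sqrt{2\pi/a_j}\;e^{t_j^2/(2a_j)} .
\]
Theorem~\ref{thm:general} and a Gaussian integration in \(t'\) give
\[
L_n(\zeta,\eta)\to\int_0^1\tau e^{-\tau(\zeta_1+\bar\eta_1)}\prod_{j\ge2}a_je^{\frac12a_j(\zeta_j+\bar\eta_j)^2}d\tau .
\]
At the point \((\Theta^{-1}\zeta,\Theta^{-1}\eta)\), the total exponent in the integrand is
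\[
-\tau(\zeta_1+\bar\eta_1)+\sum_{j\ge2}a_j\zeta_j\bar\eta_j+\frac12\sum_{j\ge2}(\zeta_j^2+\bar\eta_j^2).
\]
By \eqref{eq:KL} we must multiply by \(e^{-|\re\zeta'|^2-|\re\eta'|^2}\). Since \(2(\re\zeta_j)^2=|\zeta_j|^2+\re(\zeta_j^2)\), the result is \(B_\kappa\) up to a cocycle. \qed

\section{Soft and soft/hard edges}\label{s:soft}
Until Section~\ref{s:ae} we assume the hypotheses of Theorem~\ref{thm:slab}. We use Section~\ref{s:general} with \(V=\check Q\), and we put \(S_n=T_n^{-1}S\). Taylor's formula at \(z_n\) provides quadratic polynomials \(h_n\) for which \(q_n\to2|x|^2\) in \(C^2_{\rm loc}\). Then
\begin{equation}\label{eq:wsoft}
w_n\to1_J(x_1)e^{-2|x|^2}\ \text{ in }L^1_{\rm loc},\qquad n^dD_n\to1/\det\ddb Q(z_0).
\end{equation}

\subsection{Blow-up of the obstacle function}
We need two results of Bedford and Taylor \cite{BT}, see also \cite{GZ}. First, the Monge--Amp\`ere measure of a continuous psh function, which for \(C^{1,1}\) functions is given by the pointwise determinant, is weakly continuous under locally uniform convergence. Second, let \(v,g\) be continuous and psh near the closure of a bounded open set \(D\), and let the Monge--Amp\`ere measure of \(g\) vanish in \(D\). If \(v\le g\) on \(\partial D\), then \(v\le g\) in \(D\).

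For \(d=1\), the convexity established in the next proof is a classical property of global solutions to the obstacle problem \cite{Caffarelli}. The use of second differences goes back to \cite{BT}.

\begin{lem}[Liouville theorem]\label{lem:liouville}
Let \(u\ge0\) have a globally Lipschitz gradient on \(\C^d\) and vanish on \(\{x_1\in I\}\). Suppose that \(g=|\zeta|^2-u\) is psh, and that \(\det\ddb g=0\) a.e.\ on \(\{x_1\notin I\}\). Then \(u=2\dist(x_1,I)^2\).
\end{lem}

\begin{proof}
Fix \(h\in\C^d\) and put \(u_h=\frac12(u(\cdot+h)+u(\cdot-h))\). Then \(C_h=\sup(u-u_h)_+\) is finite, and
\[
|\zeta|^2-u_h=\tfrac12\big(g(\cdot+h)+g(\cdot-h)\big)-|h|^2
\]
is psh. We show that \(u\le u_h\). This is clear where \(x_1\in I\). After a translation and possibly a change of sign of \(\zeta\), a given component of \(\{x_1\notin I\}\) is \(\{x_1>0\}\). These operations preserve the hypotheses.

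Let \(b>0\) and \(0<\eps<1\). Since \(u\) and \(\nabla u\) vanish on \(\{x_1=0\}\), the number \(M_b=\sup_{0\le x_1\le b}u\) is finite. The psh function
\[
v=(1-\eps)(|\zeta|^2-u_h)-C_hx_1/b-\eps M_b
\]
satisfies
\[
v-g=(1-\eps)(u-u_h)-C_hx_1/b+\eps(u-M_b)-\eps|\zeta|^2 .
\]
This is non-positive for \(x_1=0\), for \(x_1=b\), and for all large \(|\zeta|\) in between. By comparison on \(\{0<x_1<b\}\cap B_R\) with \(R\) large, \(v\le g\) for \(0<x_1<b\). Letting \(\eps\to0\), we get \(u-u_h\le C_hx_1/b\). Letting \(b\to\infty\), we get \(u\le u_h\).

Since \(h\) was arbitrary, \(u\) is convex. A finite convex function that is constant on one line is constant on every parallel line, so \(u\) depends only on \(x_1\). The equation becomes \(u''=4\) outside \(I\), with \(u=u'=0\) on \(I\), and the lemma follows.
\end{proof}

\begin{lem}\label{lem:blowup}
We have \(\phi_n\to\phi(x)=2|x|^2-2\dist(x_1,I)^2\) locally uniformly.
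\end{lem}

\begin{proof}
Put \(u_n=q_n-\phi_n=n(Q-\check Q)\circ T_n\ge0\). Since \(Q-\check Q\) is \(C^{1,1}\) near \(z_0\), the gradients \(\nabla u_n\) have a common Lipschitz constant on balls that exhaust \(\C^d\). Both \(u_n\) and \(\nabla u_n\) vanish on \(S_n\), and each point of \(\{x_1\in I\}\) is a limit of points of \(S_n\). So \((u_n)\) is precompact in \(C^1_{\rm loc}\). Each limit \(u\) is non-negative, has Lipschitz gradient, and vanishes on \(\{x_1\in I\}\).

By \eqref{eq:MA}, \(\det\ddb\phi_n=1_{S_n}\det\ddb q_n\), which tends to \(1_I(x_1)\) in \(L^1_{\rm loc}\). Hence the psh function \(2|x|^2-u\) has no Monge--Amp\`ere mass on \(\{x_1\notin I\}\). As \(2|x|^2-|\zeta|^2\) is pluriharmonic, Lemma~\ref{lem:liouville} identifies \(u\).
\end{proof}

\subsection{The a priori bound}

\begin{lem}\label{lem:apriori-soft}
For all large \(n\), we have \(L_n(\zeta,\zeta)\le C(1+|\zeta|)^3e^{\phi_n(\zeta)}\) on \(\C^d\).
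\end{lem}

\begin{proof}
Suppose first that \eqref{eq:thick} holds. Let \(p\) have degree less than \(n\) and norm one, and let \(M=\max_S|p|^2e^{-nQ}\) be attained at \(a\in S\). The weighted Bernstein--Walsh inequality \cite[Appendix~B]{ST} states that \(|p|^2\le Me^{n\check Q}\) on \(\C^d\). In particular, \(a\) is a global maximum of \(|p|^2e^{-nQ}\). Lemma~\ref{lem:cauchy} in the coordinate \(z=a+\xi/\sqrt n\), together with \eqref{eq:thick}, gives \(1\ge cMn^{-d}\). Thus \(\mathbf K_n(z,z)\le Cn^de^{n\check Q(z)}\), that is, \(L_n(\zeta,\zeta)\le Ce^{\phi_n(\zeta)}\).

Now let \(d=1\), without \eqref{eq:thick}. Take \(f\in\mathcal P_n\) of norm one and put \(v=|f|^2e^{-\phi_n}\). Then \(v\to0\) at infinity, by the bound on the degree. Also \(\int_{S_n}v\,dA\le1\), since \(w_n=e^{-\phi_n}\) on \(S_n\). By \eqref{eq:MA}, \(0\le\Delta\phi_n\le C_01_{S_n}\) with \(C_0\) independent of \(n\). So the compactly supported measure \(\mu=v\,\Delta\phi_n\,dA\) has mass at most \(C_0\). The identity
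\[
\Delta v=|f'-f\,\partial\phi_n|^2e^{-\phi_n}-v\,\Delta\phi_n
\]
shows that \(v+\int\log|\cdot-\xi|^2d\mu(\xi)\) is subharmonic. This function is at most \(C_0\log(1+|\zeta|^2)+O(1)\). By the Riesz representation for subharmonic functions of logarithmic growth, there are a constant \(a\) and a positive measure \(\mu'\) of mass at most \(C_0\) such that
\[
v(\zeta)=a+\int\log\frac{|\zeta-\xi|^2}{1+|\xi|^2}\,d(\mu'-\mu)(\xi).
\]
For \(R\ge1\), the integrand has norm at most \(CR^3\) in \(L^1(B_R,dA(\zeta))\), uniformly in \(\xi\). Hence \(\int_{B_R}|v-a|\,dA\le CR^3\).

For some fixed \(R_0\), the measure \(|S_n\cap B_{R_0}|\) is bounded below for large \(n\). Integrating over this set gives \(|a|\le C\), so \(\int_{B_R}v\,dA\le CR^3\). Finally, \(\log v+C_0|\cdot-\zeta|^2\) is subharmonic, and therefore
\[
v(\zeta)\le e^{C_0}\int_{B(\zeta,1)}v\,dA\le C(1+|\zeta|)^3 .
\]
Taking the supremum over \(f\) completes the proof.
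\end{proof}

\subsection{Proof of Theorems~\ref{thm:soft} and \ref{thm:slab}}
By \eqref{eq:wsoft} and Lemmas~\ref{lem:blowup} and \ref{lem:apriori-soft}, (H1) and (H2) hold. The range of \(\frac12\nabla\phi\) is \(2I\times\R^{d-1}\), and \(\Pi\) is its interior. Moreover,
\[
m(t)=(2\pi)^{d/2}e^{|t|^2/2}\,(\gamma*1_{2J})(t_1).
\]
Theorem~\ref{thm:general} gives
\[
L_n(\zeta,\eta)\to e^{\frac12(\zeta+\bar\eta)\cdot(\zeta+\bar\eta)}\int_{2I}\frac{\gamma(t-\zeta_1-\bar\eta_1)}{(\gamma*1_{2J})(t)}\,dt .
\]
The first factor, multiplied by \(e^{-|\re\zeta|^2-|\re\eta|^2}\), equals \(G(\zeta,\eta)\) up to a cocycle. In view of \eqref{eq:KL} and \eqref{eq:wsoft}, this proves Theorem~\ref{thm:slab}. Theorem~\ref{thm:soft} is the case \(z_n=z_0\), \(A_n=A\), \(I=(-\infty,0]\), with \(J=\R\) in (i) and \(J=I\) in (ii). \qed

\subsection{Proof of Theorem~\ref{thm:ae}}\label{s:ae}
We show that \(S^*\) and a small translate of it both fit inside a coincidence set of slightly larger mass. Put \(\lambda(z)=\log(1+|z|^2)\). By \eqref{eq:growth}, there is a ball \(B\) such that
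\[
\check Q(z+h)<\min\big(Q(z),Q(z+h)\big),\qquad z\notin B,\quad|h|\le1 .
\]
In particular \(S^*-h\subset B\). Take \(\chi\in C_c^\infty\) with \(0\le\chi\le1\) and \(\chi=1\) on \(B\), and let \(g_h=\chi\,(Q-Q(\cdot+h))\). Then \(\check Q(\cdot+h)+g_h\le Q\) everywhere, with equality on \(S^*-h\). Since \(Q\in C^3\), we have \(\|g_h\|_{C^2}\le C|h|\). So \(g_h+\eps\lambda\) is psh for \(\eps=C_1|h|\), if \(C_1\) is large.

The potential \(Q_\eps=(Q+\eps\lambda)/(1+\eps)\) satisfies the standing assumptions. The functions
\[
\frac{\check Q+\eps\lambda}{1+\eps}\qquad\text{and}\qquad\frac{\check Q(\cdot+h)+g_h+\eps\lambda}{1+\eps}
\]
belong to \(\Lel\), lie below \(Q_\eps\), and touch it on \(S^*\) and \(S^*-h\), respectively. Hence the coincidence set \(S^*_\eps\) of \(Q_\eps\) contains both of these sets.

Let \(f_\eps=d!\det\ddb(Q+\eps\lambda)\). Then \(f_\eps\ge0\) on \(S^*_\eps\), and \(f_\eps\ge f_0\) on \(S^*\cup X\). Applying \eqref{eq:MA} to \(Q_\eps\) and to \(Q\), we obtain
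\[
\int_{X\cap(S^*-h)\setminus S^*}f_0\,dA\le\int_{S^*_\eps}f_\eps\,dA-\int_{S^*}f_0\,dA=(1+\eps)^d-1\le C|h| .
\]
On compact subsets of \(X\), \(f_0\) is bounded below by a positive constant. By \eqref{eq:MA}, \(S\) and \(S^*\) agree a.e.\ in \(X\). Using the last estimate for \(h\) and \(-h\), we get
\[
\int_E|1_S(z+h)-1_S(z)|\,dA(z)\le C_E|h|
\]
for each compact \(E\subset X\) and all small \(h\). Thus \(1_S\) has locally bounded variation in \(X\). By the theorems of De Giorgi and Federer \cite[Theorems~3.59 and 3.61]{AFP}, a set of locally finite perimeter has a tangent half-space at \(\mathcal H^{2d-1}\)-almost every point of its essential boundary. \qed

\end{document}
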